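\documentclass[11pt]{article}

\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage[top=21mm, bottom=22mm, left=21mm, right=21mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1.}}

\title{Hasse diagrams of almost optimal chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\sloppy

\begin{abstract}
For every $n$, we construct an $n$-element poset whose Hasse diagram has independence number $n^{1/2+o(1)}$, and hence chromatic number $n^{1/2-o(1)}$. Both exponents are best possible, and this disproves a conjecture of Suk and Tomon. As a consequence, for every fixed $d\geq 2$, the largest subposet of dimension at most $d$ that is guaranteed in every $n$-element poset has size $n^{1/2+o(1)}$. This determines the exponent in a problem of Dorais.
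\end{abstract}

\section{Introduction}

The \emph{Hasse diagram} of a poset $(P,\prec)$ is the graph on $P$ whose edges are the pairs $x\prec y$ with no element strictly between them. We write $\alpha(G)$ and $\chi(G)$ for the independence number and the chromatic number of a graph $G$. Hasse diagrams are triangle-free, so by a theorem of Ajtai, Koml\'os and Szemer\'edi \cite{AKS}, an $n$-vertex Hasse diagram $G$ satisfies
\begin{equation}\label{eq:AKS}
\alpha(G)=\Omega\big(\sqrt{n\log n}\big)\quad\text{and}\quad \chi(G)=O\big(\sqrt{n/\log n}\big).
\end{equation}
Kim \cite{Kim} proved that these bounds are tight for triangle-free graphs. However, a Hasse diagram also avoids, for every length, the cycle formed by an increasing path and an edge between its ends. It is natural to ask how much this restricts the chromatic number.

The shift graphs of Erd\H{o}s and Hajnal \cite{EH} are Hasse diagrams of logarithmic chromatic number. Bollob\'as \cite{Bol} and Ne\v{s}et\v{r}il and R\"odl \cite{NR} showed that the girth and the chromatic number can both be large, and Brightwell and Ne\v{s}et\v{r}il \cite{BN} found examples of independence number $o(n)$. The first polynomial bound is due to Suk and Tomon \cite{ST}, who used point-line incidences to achieve $\alpha(G)=O(n^{3/4})$ and $\chi(G)=\Omega(n^{1/4})$. To our knowledge, these are the best bounds in the literature. Suk and Tomon conjectured that the exponent in (\ref{eq:AKS}) can be improved, that is, there is $\eps>0$ such that $n$-vertex Hasse diagrams have chromatic number at most $n^{1/2-\eps}$.

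The 2-dimensional case is closely connected to box-Delaunay graphs and conflict-free colorings, and it has seen much recent progress. Following K\v{r}\'i\v{z} and Ne\v{s}et\v{r}il \cite{KN} and Chen, Pach, Szegedy and Tardos \cite{CPST}, Tomon \cite{Tom} constructed 2-dimensional posets whose Hasse diagrams have chromatic number $\exp(\Omega(\sqrt{\log n}))$. Keller \cite{Keller} then proved the upper bound $\exp(O(\log n/\log\log n))$. Thus, the extremal exponent is $0$ in dimension 2. Our main result determines the exponent for general posets, and disproves the conjecture of Suk and Tomon.

\begin{theorem}\label{thm:main}
For every $\eps>0$ and every sufficiently large $n$, there is an $n$-element poset whose Hasse diagram $G$ satisfies
$$\alpha(G)\leq n^{1/2+\eps}\quad\text{and}\quad \chi(G)\geq n^{1/2-\eps}.$$
\end{theorem}

One step of the proof uses compactness, so we do not get an explicit rate at which $\eps$ can tend to $0$.

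Theorem \ref{thm:main} has a geometric counterpart. The \emph{disjointness graph} of a family of curves joins two curves if they do not meet. Pach, Tardos and T\'oth \cite{PTT} showed that such a graph can be triangle-free and have logarithmic chromatic number. By a theorem of Middendorf and Pfeiffer \cite{MP} (see also \cite{PT}), every Hasse diagram is the disjointness graph of a family of curves in the plane. Hence, we get the following, where the exponents are again optimal by (\ref{eq:AKS}).

\begin{corollary}
There are $n$ curves in the plane, no three of them pairwise disjoint, such that every pairwise intersecting subfamily has size at most $n^{1/2+o(1)}$. In particular, their disjointness graph is triangle-free and has chromatic number $n^{1/2-o(1)}$.
\end{corollary}

Our second application concerns the \emph{dimension} of a poset, the least number of linear orders whose intersection is the given order. Let $f_d(n)$ be the largest $m$ such that every $n$-element poset has an $m$-element induced subposet of dimension at most $d$. Dorais asked for the growth of this function (see \cite{RY,GMP}). Dilworth's theorem gives $f_d(n)\geq \sqrt{n}$ for $d\geq 2$. Reiniger and Yeager \cite{RY} proved that $f_2(n)=O(n^{0.8295})$, and Gu\'spiel, Micek and Polak \cite{GMP} proved that $f_d(n)=O(n^{d/(d+1)})$. We show that the simple lower bound has the right exponent.

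\begin{theorem}\label{thm:dim}
If $2\leq d\leq n^{o(1)}$, then $f_d(n)=n^{1/2+o(1)}$.
\end{theorem}

\section{Posets with large chromatic number}

In this section, we prove Theorem \ref{thm:main}. We write $[n]=\{0,\dots,n-1\}$. A \emph{Hasse digraph} is an acyclic digraph in which every arc $u\to v$ is the only directed path from $u$ to $v$. Its underlying graph is the Hasse diagram of its reachability order, and its subdigraphs are also Hasse digraphs.

Fix $0<\eps<1/10$, and set
$$R=\lceil 20/\eps\rceil\quad\text{and}\quad D=\lceil 4(R+18)/\eps\rceil.$$
Let $k$ be sufficiently large with respect to $\eps$, and let $b$ be sufficiently large with respect to $k$. We construct a Hasse digraph $G$ with
\begin{equation}\label{eq:goal}
|V(G)|\geq b^{2k}\quad\text{and}\quad \alpha(G)<b^{(1+5\eps)k}.
\end{equation}
This is enough. Indeed, given a large $n$, take $b=\lceil n^{1/(2k)}\rceil$ and keep any $n$ vertices of $G$. The resulting Hasse diagram has independence number at most $n^{1/2+3\eps}$, and so chromatic number at least $n^{1/2-3\eps}$.

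Let us describe the idea. A vertex is a point $(x,y)$ of the $b^k\times b^k$ grid, written in base $b$, together with some labels. Every arc increases both $x$ and $y$. It has \emph{shape} $(i,j)$ if its ends share exactly the first $i$ digits of $x$ and the first $j$ digits of $y$. An arc of shape $(i,j)$ changes the label belonging to this shape, while the arcs spanning smaller rectangles preserve that label. Together with a condition on the remaining digits, this makes $G$ a Hasse digraph.

Giving each shape a label of its own would make the vertex set too large, and would allow an independent set to keep the labels constant. However, the shapes on an antidiagonal $i+j=s$ are pairwise incomparable, so we are free to tie their labels together by random permutations depending on the digits. Then a whole antidiagonal costs only one label, and $o(k)$ antidiagonals suffice. We show that on every large set of vertices, the label of some suitable shape is close to uniformly distributed, and this forces an arc.

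The digit-by-digit random perturbation of level sets is inspired by Tomon's construction \cite{Tom}, and we use the graph of Suk and Tomon \cite{ST} as a small gadget. The permutations define a random lift in the sense of Amit and Linial \cite{AL}. Passing to a uniform subset and selecting scales with the help of a Lipschitz function are familiar tools in fractal geometry, see e.g.\ \cite{KS}.

\head{Labels} By \cite{ST}, for every $N$ there is an $N$-vertex Hasse diagram of independence number $O(N^{3/4})$. Hence, we can fix a Hasse digraph $\Gamma$ with
$$|V(\Gamma)|=b^{24}\quad\text{and}\quad\alpha(\Gamma)=O(b^{18}).$$
Let $M=4b$. A \emph{block} is a pair $(\gamma,o)\in V(\Gamma)\times \mathbb{Z}_M^7$, and a \emph{label} is a sequence of $D$ blocks. Let $\Sigma$ be the set of labels, and let $Q=|\Sigma|$. Note that $Q\leq b^{32D}$ if $b\geq 4^7$.

\head{Three random gadgets} The first gadget tells us which antidiagonals to use. Its proof is the standard Fourier argument for random Cayley graphs.

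\begin{lemma}\label{lemma:levels}
There is a set $S\subset\{R,\dots,2k\}$ of size at most $R^2k^{1/4}$, whose elements differ pairwise by at least $2R$, and there are integers $1\leq r_s\leq R$ and $c_s\in[r_s]$ for $s\in S$, with the following property. If $1\leq r\leq R$, $c\in [r]$, and $A,B\subset[k+1]$ have size at least $k^{0.95}$, then some $s\in S\cap(A+B)$ satisfies $(r_s,c_s)=(r,c)$.
\end{lemma}

\begin{proof}
Let $N=2k+1$ and $m=\lfloor k^{1/4}\rfloor$. For each pair $(r,c)$, choose $m$ independent uniform elements of $[N]$, and assign $(r,c)$ to them. With probability tending to 1 as $k\to\infty$, all chosen elements are at least $R$ and differ pairwise by at least $2R$. By Hoeffding's inequality, we may also assume that each of the $m$-element sets $S_{r,c}$ satisfies $|\sum_{s\in S_{r,c}}e^{2\pi \mathrm{i} hs/N}|\leq m^{2/3}$ for $h=1,\dots,N-1$. By Fourier inversion, the Cauchy--Schwarz inequality and Parseval's identity, the number of $(a,a')\in A\times B$ with $a+a'\in S_{r,c}$ is at least
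$$\frac{m|A||B|}{N}-m^{2/3}\sqrt{|A||B|}.$$
This is positive, as $N/m^{1/3}=O(k^{11/12})$.
\end{proof}

The second gadget ties the labels together. Given permutations $\pi_{a,a'}$ of $\Sigma$ for $a,a'\in[b]$, let $\mathcal{L}$ be the bipartite graph between two copies of $[b]\times\Sigma$, in which $(a',\lambda)$ on the left is joined to $(a,\pi_{a,a'}(\lambda))$ on the right, for all $a,a'\in[b]$ and $\lambda\in\Sigma$.

\begin{lemma}\label{lemma:lift}
The permutations can be chosen such that every nonempty subgraph of $\mathcal{L}$ of minimum degree at least $100D$ has more than $Q/b$ vertices.
\end{lemma}

\begin{proof}
Choose the permutations independently and uniformly. Let $1\leq m\leq Q/b$ and $q=50Dm$. There are at most $(2bQ)^m\leq b^{34Dm}$ sets of $m$ vertices, and at most $\binom{m^2}{q}\leq m^q$ ways to choose $q$ pairs in such a set. If these pairs can all be edges, then they prescribe at most $m$ values of each permutation. So they are all edges with probability at most $(Q-m)^{-q}\leq (2/Q)^q$. Therefore, the probability that some $m$ vertices span at least $q$ edges is at most $b^{34Dm}(2/b)^{50Dm}\leq b^{-m}$. The sum of these bounds over $m\geq 1$ is less than 1.
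\end{proof}

The third gadget deals with the digits. A \emph{letter} is a pair $(a,a')\in[b]^2$, and its \emph{weight} is $a+a'$. Let $\xi$ assign an element of $\mathbb{Z}_M$ to every ordered pair of words of the same length. A pair $(w,w')$ of words of length $\ell$ is \emph{matched} if
$$\mathrm{weight}(w'_t)-\mathrm{weight}(w_t)\equiv \xi(w_1\dots w_{t-1},\,w'_1\dots w'_{t-1})\pmod M\qquad\text{for all }7<t\leq\ell.$$
A nonempty set $U$ of words of length $\ell$ is \emph{rich with profile} $(m_1,\dots,m_\ell)$ if the following holds for $t=1,\dots,\ell$: every prefix of length $t-1$ occurring in $U$ extends to exactly $m_t$ such prefixes of length $t$, and $m_1\cdots m_t\geq b^{t-3}$.

\begin{lemma}\label{lemma:match}
The function $\xi$ can be chosen such that whenever $7\leq \ell\leq k$, and $U,U'$ are rich sets of words of length $\ell$ with the same profile, $U\times U'$ contains a matched pair.
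\end{lemma}

\begin{proof}
Write $N_t=m_1\cdots m_t$. We ensure by induction on $\ell$ that there are always at least $N_\ell^2/(2M)^{\ell-7}$ matched pairs. For $\ell=7$, every pair is matched. Assume that the claim holds for $\ell=t<k$, with $\xi$ defined on words of length less than $t$. Choose the values of $\xi$ on words of length $t$ independently and uniformly.

Fix rich sets $U,U'$ with profile $(m_1,\dots,m_{t+1})$. Their prefixes of length $t$ also form rich sets, so the set $E$ of matched pairs of such prefixes satisfies
$$|E|\geq \frac{N_t^2}{(8b)^{t-7}}\geq 8^{-k}b^4N_t.$$
For a pair in $E$, the number of its matched extensions in $U\times U'$ lies in $[0,m_{t+1}^2]$ and has mean $m_{t+1}^2/M$. These numbers are independent for different pairs. By the Chernoff bound, their sum is at least $|E|m_{t+1}^2/(2M)\geq N_{t+1}^2/(2M)^{t-6}$, except with probability at most
$$\exp\left(-\frac{|E|}{8M}\right)\leq \exp\left(-\frac{8^{-k}b^3N_t}{32}\right).$$
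A rich set with this profile is described by listing the possible next letters for at most $kN_t$ prefixes. So there are at most $2^{2kb^2N_t}$ choices for $(U,U')$. There are at most $b^{2k}$ profiles, so the union bound finishes the induction step if $b$ is large.
\end{proof}

From now on, $S$, the permutations $\pi_{a,a'}$ and the function $\xi$ are as in these lemmas.

\head{The vertices} For $s\in S$, define the \emph{track}
$$T_s=\{(i,j)\in\{0,\dots,k-7\}^2:\ i+j=s,\ i\equiv c_s \pmod{r_s}\}.$$
The elements of $T=\bigcup_{s\in S} T_s$ are called \emph{shapes}. We order pairs of integers coordinatewise. Two shapes of $T_s$ are \emph{consecutive} if they are of the form $(i,j+r_s)$ and $(i+r_s,j)$.

A vertex of $G$ consists of two sequences $x=(x_1,\dots,x_k)$ and $y=(y_1,\dots,y_k)$ in $[b]^k$, and a label $\lambda_\varphi\in\Sigma$ for every shape $\varphi$, such that any two consecutive shapes $(i,j+r)$ and $(i+r,j)$ of a track satisfy
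\begin{equation}\label{eq:twist}
\lambda_{(i+r,j)}=\pi_{x_{i+1},\,y_{j+1}}\big(\lambda_{(i,j+r)}\big).
\end{equation}
Given $x$ and $y$, one label on each nonempty track can be chosen freely, and it determines the others. Thus, $b^{2k}\leq |V(G)|\leq b^{2k}Q^{|S|}$.

We view $x_i$, $y_j$ and $\lambda_\varphi$ as functions of the vertex, and write $x_{\leq i}=(x_1,\dots,x_i)$. For $0\leq i,j\leq k$, define the \emph{address}
$$A_{i,j}=\big(x_{\leq i},\ y_{\leq j},\ (\lambda_\psi)_{\psi\in T,\ \psi\leq(i,j)}\big).$$
Clearly, $A_{i,j}$ determines $A_{i',j'}$ if $(i',j')\leq (i,j)$. The shapes $\psi\leq(i,j)$ of a track form a run of consecutive shapes, and the relations (\ref{eq:twist}) between them only use digits of $x_{\leq i}$ and $y_{\leq j}$. Therefore, we have the following.
\begin{itemize}
\item[($*$)] Given $x_{\leq i}$ and $y_{\leq j}$, the label of one shape $\psi\leq (i,j)$ determines the labels of all shapes $\psi'\leq(i,j)$ on the same track.
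\end{itemize}
For a shape $\varphi=(i,j)$, let $A^-_\varphi$ be the address $A_\varphi$ with the entry $\lambda_\varphi$ removed. Moreover, let $\ell(\varphi)=k-\max\{i,j\}\geq 7$, and for $0\leq t\leq \ell(\varphi)$, define the word
$$W^\varphi_t=(x_{i+1},y_{j+1})\dots(x_{i+t},y_{j+t}).$$
For $t\geq 1$, let $\sigma^\varphi_t=x_{i+t}+y_{j+t}$ be the weight of its last letter. We omit the superscript when $\varphi$ is clear.

\head{The arcs} Let $\varphi=(i,j)\in T$ and $1\leq d\leq D$. There is an arc $u\to v$ of \emph{shape} $\varphi$ and \emph{index} $d$ if the following conditions hold, where $(\gamma,o)$ and $(\gamma',o')$ denote the $d$-th blocks of $\lambda_\varphi(u)$ and $\lambda_\varphi(v)$.
\begin{itemize}
\item[(a)] $A^-_\varphi(u)=A^-_\varphi(v)$, $x_{i+1}(u)<x_{i+1}(v)$ and $y_{j+1}(u)<y_{j+1}(v)$.
\item[(b)] The first $d-1$ blocks of $\lambda_\varphi(u)$ and $\lambda_\varphi(v)$ agree, and $\gamma\to\gamma'$ is an arc of $\Gamma$.
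\item[(c)] For $t=1,\dots,\ell(\varphi)$, we have modulo $M$ that
$$\sigma_t(v)-\sigma_t(u)\equiv\begin{cases} o'_t-o_t&\text{if }t\leq 7,\\ \xi\big(W_{t-1}(u),W_{t-1}(v)\big)&\text{if }t>7.\end{cases}$$
\end{itemize}
The shape and the index of an arc are determined by its ends.

\begin{lemma}\label{lemma:hasse}
$G$ is a Hasse digraph.
\end{lemma}

\begin{proof}
By (a), every arc strictly increases both $x$ and $y$ in the lexicographic order, so $G$ is acyclic. Let $u\to v$ be an arc of shape $\varphi=(i,j)$ and index $d$, and consider a directed path from $u$ to $v$. All vertices of the path have the same $x_{\leq i}$ and $y_{\leq j}$, so every step has shape $\psi\geq\varphi$. By (a), the steps with $\psi\neq\varphi$ preserve $\lambda_\varphi$. As $\lambda_\varphi(u)\neq\lambda_\varphi(v)$, some step has shape $\varphi$. Let $d'$ be the smallest index of such a step.

The first $d'-1$ blocks of $\lambda_\varphi$ are constant along the path. The $d'$-th block changes only in the steps of shape $\varphi$ and index $d'$, and in each of these, its first coordinate moves along an arc of $\Gamma$. Since $\Gamma$ is acyclic, $\lambda_\varphi(u)$ and $\lambda_\varphi(v)$ first differ in the $d'$-th block, so $d'=d$. Since $\Gamma$ is a Hasse digraph, there is exactly one step $u'\to v'$ of shape $\varphi$ and index $d$. In particular, the $d$-th block of $\lambda_\varphi$ is the same for $u$ and $u'$, and it is the same for $v'$ and $v$.

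We show by induction on $t\leq\ell(\varphi)$ that $W_t(u)=W_t(u')$ and $W_t(v')=W_t(v)$. This is trivial for $t=0$. If it holds for $t-1$, then the right-hand side of (c) is the same for the arcs $u\to v$ and $u'\to v'$. Hence,
$$\big(\sigma_t(u')-\sigma_t(u)\big)+\big(\sigma_t(v)-\sigma_t(v')\big)\equiv 0\pmod{4b}.$$
The left-hand side is the sum of four differences of digits. Each of them lies in $[b]$, because the earlier digits agree, and $x$ and $y$ increase along the path. So all four differences are zero, completing the induction.

For $t=\ell(\varphi)$, we get that $x(u)=x(u')$ or $y(u)=y(u')$. As every arc changes both $x$ and $y$, this forces $u=u'$. Similarly, $v'=v$, so the path is the arc $u\to v$.
\end{proof}

\head{Choosing a shape} It remains to bound $\alpha(G)$. We use the Shannon entropy $H$, and in the rest of this section, all entropies and logarithms without a subscript are to base $b$. Write
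$$\Lambda=|S|\log Q\leq 32DR^2k^{1/4}.$$
The next lemma finds the shape at which we look for an arc. Note that the required size of $k$ does not depend on $b$.

\begin{lemma}\label{lemma:shape}
Let $k$ be sufficiently large with respect to $\eps$, and let $b\geq 4^7$. Consider any probability distribution on $V(G)$ with $H(x,y)\geq(1+4\eps)k$. Then some track has consecutive shapes $\varphi=(i,j+r)$ and $\varphi'=(i+r,j)$ with $i,j\geq R$ such that
\begin{itemize}
\item[(i)] $H(x_{i+1}\mid A_\varphi)\geq\eps/2$ and $H(y_{j+1}\mid A_{\varphi'})\geq\eps/2$,
\item[(ii)] $H(W^\varphi_1\mid A_\varphi)\geq 1+\eps/2$, and $H(W^\varphi_t\mid A_\varphi)\geq t$ for $t=1,\dots,\ell(\varphi)$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that there is a sequence of counterexamples with $k\to\infty$. Asymptotic notation in this proof refers to this sequence. In particular, $\Lambda=o(k)$.

Let $g(i,j)=H(x_{\leq i},y_{\leq j})$. By ($*$), we have $g(i,j)\leq H(A_{i,j})\leq g(i,j)+\Lambda$. Also by ($*$), the address $A_{a+1,j}$ is determined by $A_{a,j}$, $x_{a+1}$, and one label from each track that has a shape $\psi\leq(a+1,j)$ but no shape $\psi\leq(a,j)$. For fixed $j$, each track occurs in this way for at most one $a$. Hence, the chain rule gives
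\begin{equation}\label{eq:chain}
\Big|\sum_{a=i}^{i'-1}H(x_{a+1}\mid A_{a,j})-\big(g(i',j)-g(i,j)\big)\Big|\leq 2\Lambda\qquad\text{for }i\leq i'.
\end{equation}
The same holds with the roles of $x$ and $y$ exchanged.

\smallskip
\emph{A point at which the entropy is almost linear.} Increasing one argument of $g$ by 1 increases $g$ by an amount in $[0,1]$. Thus, after passing to a subsequence, the functions $g(\lfloor zk\rfloor,\lfloor z'k\rfloor)/k$ converge uniformly to a function $f(z,z')$ on $[0,1]^2$. It is nondecreasing and 1-Lipschitz in each variable, with $f(0,0)=0$ and $f(1,1)\geq 1+4\eps$. Let $\mathcal{Z}$ be the closed set of points $(z,z')\in[0,1]^2$ such that
\begin{equation}\label{eq:growth}
f(z+t,z'+t)-f(z,z')\geq(1+\eps)t\qquad\text{for all }0\leq t\leq 1-\max\{z,z'\}.
\end{equation}
We claim that $\mathcal{Z}$ has positive measure. For $0<c<\eps$, the function $F(t)=f(t,t+c)-(1+\eps)t$ is 2-Lipschitz on $[0,1-c]$, with $F(0)\leq\eps$ and $F(1-c)\geq 3\eps$. For every $h\in[\eps,3\eps]$, the largest $t$ with $F(t)\leq h$ satisfies $F(t)=h$ and $(t,t+c)\in\mathcal{Z}$. Hence, the set of $t$ with $(t,t+c)\in\mathcal{Z}$ has measure at least $\eps$, and the claim follows from Fubini's theorem.

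By Rademacher's theorem, $f$ is differentiable at some $(z,z')\in\mathcal{Z}\cap(0,1)^2$. Its gradient $(\rho,\rho')$ at this point satisfies $\rho,\rho'\leq 1$ and $\rho+\rho'\geq1+\eps$, so $\rho,\rho'\geq\eps$. Let $\eta=\eps^2/1000$, and fix $0<\tau<1-\max\{z,z'\}$ such that
$$|f(z+a,z'+a')-f(z,z')-\rho a-\rho'a'|\leq\eta\tau\qquad\text{for }0\leq a,a'\leq\tau.$$
Set $i_0=\lfloor zk\rfloor$, $j_0=\lfloor z'k\rfloor$, $L=\lfloor\tau k\rfloor$, $i_1=i_0+L$ and $j_1=j_0+L$, and define
$$p_i=H(x_{i+1}\mid A_{i,j_1})\quad\text{and}\quad q_j=H(y_{j+1}\mid A_{i_1,j}).$$
If $k$ is large, then (\ref{eq:chain}) implies that for $0\leq a\leq L$,
\begin{equation}\label{eq:linear}
\sum_{i=i_0}^{i_0+a-1}p_i\geq\rho a-3\eta L\quad\text{and}\quad\sum_{j=j_0}^{j_0+a-1}q_j\geq\rho'a-3\eta L.
\end{equation}

\smallskip
\emph{Good positions.} Say that $i$ is \emph{$x$-good} if $i_0\leq i<i_0+\eps L/10$ and
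$$p_i+\dots+p_{i+t-1}\geq(\rho-\eps/4)t\qquad\text{for all }1\leq t\leq i_1-i.$$
Define \emph{$y$-good} positions $j$ in the same way, using $j_0,j_1,q_j$ and $\rho'$. Consider the function
$$P(a)=\sum_{i=i_0}^{i_0+a-1}p_i-(\rho-\eps/4)a\qquad (0\leq a\leq L).$$
We have $P(0)=0$ and $P(a+1)\leq P(a)+1$. Moreover, (\ref{eq:linear}) gives $P(a)>\eps^2L/50$ for $a\geq\eps L/10$. For an integer $0\leq h\leq\eps^2L/50$, let $a$ be the largest integer with $P(a)\leq h$. Then $i_0+a$ is $x$-good and $P(a)>h-1$, so different values of $h$ give different positions. Hence, there are at least $\eps^2L/50$ $x$-good positions, and similarly, at least $\eps^2L/50$ $y$-good positions.

The gaps between successive $y$-good positions add up to at most $\eps L/10$, so at most $\eps^2L/200$ of them exceed $R$. Thus, there is $1\leq r\leq R$ such that $j$ and $j+r$ are both $y$-good for $\Omega(k)$ values of $j$. Also, some residue class $c$ modulo $r$ contains $\Omega(k)$ $x$-good positions $i$. Apply Lemma \ref{lemma:levels} to these sets of values of $i$ and of $j+r$. We get an $x$-good $i$, and $y$-good $j$ and $j'=j+r$, such that $s=i+j'\in S$, $r_s=r$ and $i\equiv c_s\pmod r$. If $k$ is large, then $R\leq i,j$, $i+r\leq i_1\leq k-7$ and $j'\leq j_1\leq k-7$. So $\varphi=(i,j')$ and $\varphi'=(i+r,j)$ are consecutive shapes of $T_s$.

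\smallskip
\emph{Checking (i) and (ii).} As conditioning does not increase entropy,
$$H(x_{i+1}\mid A_\varphi)\geq p_i\geq\rho-\eps/4\geq\eps/2,$$
and similarly $H(y_{j+1}\mid A_{\varphi'})\geq q_j\geq\eps/2$. This proves (i).

For $t\leq L/2$, reveal the digits of $W_t=W^\varphi_t$ in the order $x_{i+1},y_{j'+1},x_{i+2},y_{j'+2},\dots$. The address $A_\varphi$ and the digits preceding $x_{i+a+1}$ are determined by $A_{i+a,j_1}$. Likewise, $A_\varphi$ and the digits preceding $y_{j'+a+1}$ are determined by $A_{i_1,j'+a}$. Therefore,
$$H(W_t\mid A_\varphi)\geq\sum_{a=0}^{t-1}(p_{i+a}+q_{j'+a})\geq(\rho+\rho'-\eps/2)t\geq(1+\eps/2)t.$$
For $L/2<t\leq\ell(\varphi)$, we use (\ref{eq:growth}) instead:
\begin{align*}
H(W_t\mid A_\varphi)&\geq g(i+t,j'+t)-g(i,j')-\Lambda\\
&\geq g(i_0+t,j_0+t)-g(i_0,j_0)-\eps L/5-\Lambda\\
&\geq(1+\eps)t-\eps L/5-o(k)\geq t.
\end{align*}
So (ii) also holds if $k$ is large, a contradiction.
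\end{proof}

\head{Finding an arc} Fix $k$ such that Lemmas \ref{lemma:levels} and \ref{lemma:shape} hold and $32DR^2k^{1/4}\leq\eps k/2$. From now on, $o(1)$ refers to $b\to\infty$, uniformly in all other choices. Together with Lemma \ref{lemma:hasse}, the following lemma proves (\ref{eq:goal}).

\begin{lemma}
If $b$ is sufficiently large, then every $I\subset V(G)$ with $|I|\geq b^{(1+5\eps)k}$ contains both ends of an arc.
\end{lemma}

\begin{proof}
\emph{Step 1: a uniform subset.} If $(\gamma,o)$ is a block of $\lambda_\varphi$, define its \emph{offset} as
$$\theta=(\sigma^\varphi_t-o_t)_{t=1}^{7}\in\mathbb{Z}_M^7.$$
Call the following functions of a vertex \emph{basic}: the digits of $x$ and $y$, and the values $\gamma$, $o$ and $\theta$ for every block of every label. A \emph{variable} is a tuple formed by a set of basic functions. The number $K$ of variables does not depend on $b$. A \emph{fiber} of a variable $X$ is a level set of $X$ in $I$.

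Let $\Psi=(1+\log_2|I|)^K=b^{o(1)}$. By the pigeonhole principle, there are $I'\subset I$ with $|I'|\geq|I|/\Psi$, and a number $n_X$ for each variable $X$, such that every fiber of $X$ meeting $I'$ has size in $[n_X,2n_X)$. There are at most $|I|/n_X$ such fibers. As long as some fiber of some $X$ contains a positive number, but fewer than $n_X/(2K\Psi)$, of the remaining elements of $I'$, delete these elements. In total, we delete at most $|I|/(2\Psi)\leq|I'|/2$ elements. Let $J$ be the remaining set.

We now work with a uniformly random vertex of $J$, and only consider values attained on $J$. All values of a variable $X$ have the same probability up to a factor $b^{o(1)}$, so this probability is $b^{-H(X)+o(1)}$. Applying this to $X$ and to $(X,X')$ gives the following.
\begin{itemize}
\item[($**$)] For any variables $X$ and $X'$, every value of $X$ occurs together with $b^{H(X'\mid X)+o(1)}$ values of $X'$.
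\end{itemize}
Moreover, $H(x,y)\geq\log|J|-\Lambda\geq(1+4\eps)k$. Let $\varphi=(i,j+r)$ and $\varphi'=(i+r,j)$ be the shapes given by Lemma \ref{lemma:shape}, lying on the track $T_s$. We write $W_t=W_t^\varphi$ and $\ell=\ell(\varphi)$.

\smallskip
\emph{Step 2: the label $\lambda_\varphi$ is almost uniform.} Fix a value of $A_{i,j}$. By (\ref{eq:twist}), every vertex of $J$ with this value defines the edge of $\mathcal{L}$ between $(y_{j+1},\lambda_\varphi)$ and $(x_{i+1},\lambda_{\varphi'})$. Let $\mathcal{L}'$ be the graph formed by these edges.

The degree of a left vertex of $\mathcal{L}'$ is the number of values of $x_{i+1}$ occurring with the given value of $(A_{i,j},y_{j+1},\lambda_\varphi)$. This triple is determined by $A_\varphi$, so by (i) and ($**$), the degree is at least $b^{\eps/2-o(1)}\geq100D$. The same holds for the right vertices, as $(A_{i,j},x_{i+1},\lambda_{\varphi'})$ is determined by $A_{\varphi'}$. By Lemma \ref{lemma:lift}, $\mathcal{L}'$ has more than $Q/b$ vertices, and thus more than $Q/b$ edges. Each value of $\lambda_\varphi$ accounts for at most $b^2$ edges, so ($**$) gives
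$$H(\lambda_\varphi\mid A_{i,j})\geq\log Q-3-o(1).$$

We claim that $A_\varphi^-$ is determined by $A_{i,j}$ and the digits $y_{j+1},\dots,y_{j+r}$. Indeed, a shape $\psi<\varphi$ lies on a track $T_{s'}$ with $R\leq s'\leq s-2R\leq i+j-R$. As $i,j\geq R$, the antidiagonal with sum $s'$ has more than $R$ consecutive points between $(0,0)$ and $(i,j)$, and one of them belongs to $T_{s'}$. Its label is part of $A_{i,j}$, so the claim follows from ($*$) applied at $\varphi$. These digits have entropy at most $R$, and $W_7$ has entropy at most 14. Therefore,
\begin{equation}\label{eq:label}
H(\lambda_\varphi\mid A_\varphi^-,W_7)\geq\log Q-R-18.
\end{equation}

\smallskip
\emph{Step 3: choosing the index.} Let $\delta=\eps/4\geq(R+18)/D$. By (\ref{eq:label}) and the chain rule, there is $d$ such that the $d$-th block $(\gamma,o)$ of $\lambda_\varphi$ satisfies
$$H(\gamma,o\mid Z,W_7)\geq 24+7\log M-\delta,$$
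where $Z$ consists of $A_\varphi^-$ and the first $d-1$ blocks of $\lambda_\varphi$. Let $\theta$ be the offset of this block. Given $W_7$, the variables $o$ and $\theta$ determine each other, so the same inequality holds with $\theta$ in place of $o$. As $\gamma$ has $b^{24}$ and $\theta$ has $M^7$ possible values, we get that
\begin{equation}\label{eq:gamma}
H(\gamma\mid Z,\theta)\geq24-\delta,
\end{equation}
and that the mutual information of $(\gamma,\theta)$ and $W_7$ given $Z$ is at most $\delta$.

Let $Y=(Z,\theta,\gamma)$. We claim that
\begin{equation}\label{eq:words}
H(W_t\mid Y)\geq H(W_t\mid A_\varphi)-\delta\qquad\text{for }t=1,\dots,\ell.
\end{equation}
For $t\leq7$, the bound on the mutual information gives $H(W_t\mid Y)\geq H(W_t\mid Z)-\delta$, and $Z$ is determined by $A_\varphi$. For $t>7$, we have $H(W_t\mid Y,W_7)\geq H(W_t\mid A_\varphi,W_7)$, since $Y$ is determined by $(A_\varphi,W_7)$. Adding this to the case $t=7$ proves (\ref{eq:words}).

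\smallskip
\emph{Step 4: the arc.} Fix a value of $(Z,\theta)$, and consider only the vertices of $J$ with this value. By (\ref{eq:gamma}) and ($**$), $\gamma$ takes at least $b^{23}$ values on them. For each of these values, the letter $W_1$ takes at least $b^{1+\eps/4-o(1)}>2b$ values, by (ii), (\ref{eq:words}) and ($**$). The grid $[b]^2$ is covered by $2b-1$ lines of slope 1, so among these letters there are two, $e_1$ and $e_2$, such that $e_1$ is smaller than $e_2$ in both coordinates.

There are at most $b^4$ choices for $(e_1,e_2)$, so the same pair works for at least $b^{19}>\alpha(\Gamma)$ values of $\gamma$. Two of these values form an arc $\gamma_1\to\gamma_2$ of $\Gamma$. For $h=1,2$, let $J_h$ be the set of vertices of $J$ with the fixed value of $(Z,\theta)$, with $\gamma=\gamma_h$ and with $W_1=e_h$. Both sets are nonempty. Every pair $(u,v)\in J_1\times J_2$ satisfies conditions (a) and (b) for the shape $\varphi$ and index $d$. As $\theta(u)=\theta(v)$, it also satisfies (c) for $t\leq7$.

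Let $m_1=1$. For $2\leq t\leq\ell$, let $m_t$ be the minimum, over the values of $(Y,W_{t-1})$, of the number of values of $W_t$ occurring with it. By ($**$), we have $m_t=b^{H(W_t\mid Y,W_{t-1})+o(1)}$. So (ii) and (\ref{eq:words}) give
$$m_1\cdots m_t=b^{H(W_t\mid Y)-H(W_1\mid Y)+o(1)}\geq b^{t-\delta-2-o(1)}\geq b^{t-3}.$$
Thus, keeping exactly $m_t$ extensions of each retained prefix of length $t-1$, we find rich subsets of $W_\ell(J_1)$ and $W_\ell(J_2)$ with profile $(m_1,\dots,m_\ell)$. By Lemma \ref{lemma:match}, there are $u\in J_1$ and $v\in J_2$ such that $(W_\ell(u),W_\ell(v))$ is matched. This is condition (c) for $t>7$, so $u\to v$ is an arc of $G$.
\end{proof}

This finishes the proof of Theorem \ref{thm:main}.

\section{Subposets of small dimension}

We deduce Theorem \ref{thm:dim} by counting orders of small dimension. This is a standard way to bound the dimension from below, see e.g.\ \cite{HMT}.

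\begin{proof}[Proof of Theorem \ref{thm:dim}]
Every $n$-element poset has a chain or an antichain of size at least $\sqrt n$, and these have dimension at most 2. So it suffices to prove the upper bound.

Let $G$ be an $n$-vertex Hasse digraph with $\alpha=\alpha(G)\leq n^{1/2+o(1)}$, given by Theorem \ref{thm:main}. Keep each arc independently with probability $1/2$, and let $\prec$ be the reachability order of the resulting digraph. As $G$ is a Hasse digraph, an arc $u\to v$ is kept if and only if $u\prec v$.

Let $m=\lceil8d\alpha\log_2n\rceil$, and let $X$ be a set of $m$ vertices. By Tur\'an's theorem, $X$ spans at least $m(m/\alpha-1)/2$ arcs of $G$. The restriction of $\prec$ to $X$ determines which of them are kept, so it equals any given order with probability at most $2^{-m(m/\alpha-1)/2}$. There are at most $(m!)^d\leq n^{dm}$ orders of dimension at most $d$ on $X$. Hence, the probability that some $m$-element subposet has dimension at most $d$ is at most
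$$n^{(d+1)m}\,2^{-m(m/\alpha-1)/2}<1.$$
Therefore, $f_d(n)<m=n^{1/2+o(1)}$.
\end{proof}

\end{document}
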